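\documentclass[11pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[top=1.3in,bottom=1.6in,left=1.3in,right=1.3in]{geometry}
\usepackage{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}
\newcommand{\FF}{\mathbb F}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\CC}{\mathbb C}
\newcommand{\Aff}{\mathbb A}
\newcommand{\PP}{\mathbb P}
\newcommand{\Gal}{\mathrm{Gal}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\Frob}{\mathrm{Frob}}
\title{Character sums and zeta functions of Kummer covers in polynomial time}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
\small Let $\chi$ be a multiplicative character of order $m$ of a finite field $\FF_q$. We prove that complete sums of $\chi$ at polynomial arguments, of fixed degree and in any fixed number of variables, can be evaluated exactly in time polynomial in $m$ and $\log q$. It follows that the zeta function of a Kummer cover of a variety of bounded degree, in an affine space of fixed dimension, can be computed in time polynomial in both $\log q$ and the degree of the cover. The algorithms are deterministic except for factoring polynomials over finite fields. They rest on \'etale cohomology and on the degeneration of an explicitly solved Riemann--Hilbert problem.
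\end{abstract}

\section{Introduction}\label{sec:intro}

Let $\FF_q$ be a finite field of characteristic $p$, and let $Y\subset\Aff^n$ be a hypersurface over $\FF_q$. A central problem of algorithmic number theory asks whether, for fixed $n$, the zeta function of $Y$ can be computed in time polynomial in $\log q$ and in the degree of $Y$; see Wan \cite{wan}. The known $p$-adic algorithms are polynomial in the degree but exponential in $\log p$. The $\ell$-adic algorithms, which go back to Schoof \cite{schoof}, are polynomial in $\log q$. However, they mainly concern curves, abelian varieties and surfaces, and their cost is in general at least exponential in the Betti numbers. Section \ref{sec:problems} reviews this work.

We solve the problem in every dimension for Kummer covers of varieties of bounded degree. Theorem \ref{thm:sums} evaluates multiplicative character sums in time polynomial in $\log q$ and in the order of the character, and Theorem \ref{thm:zeta} deduces the zeta functions. Theorem \ref{thm:artin} treats characters of bounded degree of arbitrary Galois covers in large characteristic. As an illustration, fix $n$ and $d$, and let $g\in\FF_q[x_1,\dots,x_n]$ have degree at most $d$. Then the zeta function of
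$$g(x_1^m,\dots,x_n^m)=0$$
can be computed in expected time $(m\log q)^{O(1)}$, although the middle Betti number of this hypersurface is typically of order $m^n$.

Two limitations should be stated. We do not solve the problem for general hypersurfaces of growing degree, not even for plane curves. Our method needs the cohomology to break up into pieces of bounded rank. Moreover, the exponents in our running times grow very quickly with $n$ and $d$, so the algorithms are not practical.

We now outline the argument. A character sum is determined by its residues modulo small primes $\ell\equiv1\pmod m$. Each residue is a trace of Frobenius on the cohomology of an $\FF_\ell$-sheaf of rank one. We eliminate the variables one at a time. At each step we have a local system $V$ of bounded rank on the complement $U$ of boundedly many points in the affine line over a function field $K$, and we need the Galois module $H^1(U_{\bar K},V)$. All classes in this group are split by a single Galois cover of $U_{\bar K}$ of degree $\ell^{O(1)}$. It therefore suffices to find all covers with given branch points $b_1,\dots,b_s,\infty$ and given group $H$ in time polynomial in $|H|$.

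For this we double the branch points. Consider the cover with monodromy $g_i^{-1}$ at $b_i$ and $g_i$ at $b_i+t$. For small $t$ its function field is generated by the coordinates of a series $\mathbf Y$ with values in the group algebra of $H$. This series solves a linear equation
$$\mathbf Y=1+\sum_{i=1}^s P_i\bigl(\mathbf Y(1-T_i^{-1})\bigr),$$
where $T_i$ is a binomial series and $P_i$ takes the principal part at $b_i$. We show that $\mathbf Y$ satisfies an algebraic equation of degree $|H|^{O(1)}$ in all variables, so that linear algebra recovers the equation. As $t$ tends to infinity the points $b_i+t$ disappear, and an arbitrary cover branched at the $b_i$ and at $\infty$ remains.

Several ingredients are borrowed. Gluing covers from cyclic pieces is Harbater's patching method \cite{harbater}; see also Haran--V\"olklein \cite{hv}. The doubled tuples are Fried's Harbater--Mumford tuples \cite{fried}, and the equation for $\mathbf Y$ is the classical Birkhoff factorization near the identity. The idea of computing a family of covers by patching at the boundary and then algebraizing is due to Couveignes \cite{couveignes}. Computing \'etale cohomology from finite covers is the approach of Madore--Orgogozo \cite{mo}, Jin \cite{jin} and Levrat \cite{levrat}.

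Section \ref{sec:problems} formulates the problems and Section \ref{sec:results} contains our theorems. In Section \ref{sec:fields} we collect algorithms for function fields. We construct the covers in Section \ref{sec:covers} and use them to compute cohomology in Section \ref{sec:cohomology}. The theorems are deduced in Section \ref{sec:proofs}.

We keep the following conventions. For a field $K$ we write $\bar K$ for an algebraic closure, $K^s$ for the separable closure and $G_K$ for the absolute Galois group. Logarithms are to base two, and $\zeta_m=e^{2\pi i/m}$. The field $\FF_q$ is given by an irreducible polynomial over $\FF_p$, and polynomials are written densely. An \emph{algorithm} is a deterministic algorithm which may call a subroutine for factoring univariate polynomials over finite fields. The letter $c$ denotes constants which depend only on the quantities declared fixed, and which may change from line to line.

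\section{Point counting problems}\label{sec:problems}

Here we formulate the general problem and the case which we solve, and we compare them with earlier work.

\vspace{0.3cm}
\noindent{\bf Problem $(Z)$.} \emph{Fix $n$. Compute the zeta function of a hypersurface of degree $d$ in $\Aff^n$ over $\FF_q$ in time polynomial in $d$ and $\log q$.}
\vspace{0.3cm}

Lauder and Wan \cite{lw} solved Problem $(Z)$ in small characteristic. We shall use their theorem in the following form. For a fixed number of variables and of equations, the number of solutions in $\FF_q$ of a system of degree at most $d$ can be computed in time polynomial in $p$, $d$ and $\log q$. Harvey \cite{harvey} lowered the dependence on $p$ to $p^{1/2+o(1)}$. For a fixed scheme over $\ZZ$ he also obtained polynomial time on average over $p$.

For a single large prime, even the case of fixed degree is difficult. Schoof \cite{schoof} treated elliptic curves, and Pila \cite{pila} and Adleman--Huang \cite{ah} treated curves of fixed genus and abelian varieties of fixed dimension. Edixhoven, Couveignes and their collaborators \cite{ec} computed the Galois representations of modular forms in polynomial time. The epilogue of \cite{ec} raises the question for varieties of higher dimension. Saxena and Venkatesh \cite{sv} gave a randomized algorithm for the reductions of a fixed smooth projective surface. For curves of growing genus there is Kedlaya's quantum algorithm \cite{kedlaya}.

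For Kummer covers, Problem $(Z)$ comes down to the next problem.

\vspace{0.3cm}
\noindent{\bf Problem $(S)$.} \emph{Fix $n,d,r$. Given polynomials $f_1,\dots,f_r$ of degree at most $d$ in $n$ variables over $\FF_q$, and characters $\chi_1,\dots,\chi_r$ of $\FF_q^\times$ of order dividing $m$, compute
$$\sum_{x\in\FF_q^n}\chi_1(f_1(x))\cdots\chi_r(f_r(x))\in\ZZ[\zeta_m]$$
in time polynomial in $m$ and $\log q$. Here $\chi_i(0)=0$.}
\vspace{0.3cm}

The answer has $\varphi(m)$ integer coordinates, so a polynomial dependence on $m$ cannot be avoided. Jacobi sums can be computed by lattice reduction, because their prime factorization is known; see Buhler--Koblitz \cite{bk} and van Wamelen \cite{vw}. The next examples are Greene's hypergeometric functions \cite{greene}, which up to elementary factors are the sums
\begin{equation}\label{eq:hyper}
\sum_{x\in\FF_q^n}\gamma(1-tx_1\cdots x_n)\prod_{i=1}^n\alpha_i(x_i)\beta_i(1-x_i)
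\end{equation}
for characters $\alpha_i,\beta_i,\gamma$ and $t\in\FF_q$. For a fixed hypergeometric motive, Costa--Kedlaya--Roe \cite{ckr} compute the Frobenius traces modulo $p$ in polynomial time on average over $p$.

\section{Statements of results}\label{sec:results}

We fix positive integers $n,d,r$. Let $m$ divide $q-1$. A character $\chi$ of $\FF_q^\times$ of order $m$ is specified by the element $\omega\in\FF_q$ of order $m$ such that $\chi(a)=\zeta_m^j$ whenever $a^{(q-1)/m}=\omega^j$. The first theorem solves Problem $(S)$, and it allows the sum to run over a subvariety.

\begin{theorem}\label{thm:sums}
There is an algorithm with the following specification. The input consists of $\FF_q$, a character $\chi$ of order $m$, residues $a_1,\dots,a_r$ modulo $m$, and polynomials $f_1,\dots,f_r,g_1,\dots,g_r\in\FF_q[x_1,\dots,x_n]$ of degree at most $d$. The output is
$$\sum_x\chi(f_1(x))^{a_1}\cdots\chi(f_r(x))^{a_r}\in\ZZ[\zeta_m],$$
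where $x$ runs over the points of $\FF_q^n$ at which all $g_i$ vanish and no $f_i$ vanishes. The running time is at most $(2m\log q)^c$.
\end{theorem}

No smoothness assumption is made, and $p$ is arbitrary. In particular the theorem applies to (\ref{eq:hyper}). It has the following consequence for Problem $(Z)$.

\begin{theorem}\label{thm:zeta}
There is an algorithm which, given $g_1,\dots,g_r\in\FF_q[x_1,\dots,x_n]$ of degree at most $d$ and positive integers $m_1,\dots,m_n\leq m$, computes the zeta function of
$$Y:\quad g_i(x_1^{m_1},\dots,x_n^{m_n})=0\qquad(1\leq i\leq r)$$
in time at most $(2m\log q)^c$.
\end{theorem}

This includes all cyclic covers $y^m=f(x)$ with $f$ of bounded degree in a bounded number of variables.

The third theorem concerns covers which need not be abelian. Let $X=\mathrm{Spec}(A)\subseteq\Aff^n$ be defined over $\FF_q$ by polynomials of degree at most $d$. Let $G$ be a group of order $m$, given by its multiplication table. A \emph{$G$-torsor of size $D$} is a $G$-torsor $Y=\mathrm{Spec}(B)\to X$ together with an $A$-basis of $B$, in which the structure constants and the action of $G$ are given by polynomials of degree at most $D$, where $D\geq1$. For $x\in X(\FF_q)$ and $y\in Y(\bar\FF_q)$ above $x$, let $\Frob_x\in G$ be the element which moves $y$ to its image under the $q$-th power map. Its conjugacy class depends only on $x$.

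\begin{theorem}\label{thm:artin}
There are a constant $c$ and an algorithm which, given $X$, a $G$-torsor of size $D$ over $X$, and the character $\psi:G\to\ZZ[\zeta_m]$ of a complex representation of dimension at most $r$, computes
$$\sum_{x\in X(\FF_q)}\psi(\Frob_x)$$
in time at most $(2mD\log q)^c$, provided that $p>(2mD\log q)^c$.
\end{theorem}

With Berlekamp's randomized factoring method \cite{berlekamp} as the subroutine, our algorithms always return the correct answer and run in expected polynomial time. This statement is unconditional. Deterministic polynomial time factoring over prime fields is announced in the preprint \cite{openai}, and factoring over any finite field reduces to that case by \cite{berlekamp}. That result would remove all randomness from our algorithms. None of our proofs depends on it.

\section{Function fields and Puiseux series}\label{sec:fields}

This section sets up the model of computation and proves three auxiliary lemmas.

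A \emph{presented field} is a field $K=\FF_q(u_1,\dots,u_j)[z]/(P)$ with $P$ irreducible and separable. Its elements are written as polynomials in $z$ with rational functions as coefficients. The number of variables, in fields and in polynomials over them, will always be bounded in terms of the fixed quantities. The \emph{size} of a collection of data is the least $\Delta\geq2$ which bounds the number of items, the total degrees of all polynomials, numerators and denominators in them, the orders of the finite groups in them, and the auxiliary prime $\ell$ if there is one.

We call an algorithm \emph{polynomial} if there is a constant $c$ such that, on every input of size $\Delta$ with $p>\Delta^c$, it is correct, it runs in time $(\Delta\log q)^c$, and it only produces data of size at most $\Delta^c$. This property survives composing a bounded number of algorithms, and running one algorithm on polynomially many inputs. When we construct a polynomial algorithm we may thus assume that $p$ exceeds every degree which occurs. Then all finite extensions which occur are separable, and no nonzero polynomial which occurs vanishes at all points with coordinates in $\FF_p$.

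\begin{lemma}\label{lem:fields}
For a presented field $K$ there are polynomial algorithms for the following tasks.
\begin{itemize}
\item[(i)] Solving linear systems and computing characteristic polynomials over $K$.
\item[(ii)] Factoring in $K[Z]$, and writing an \'etale $K$-algebra as a product of presented fields.
\item[(iii)] Computing the group of a finite Galois extension of $K$, and the fixed field of a subgroup.
\item[(iv)] Computing the largest Galois subextension of a finite extension $L/K$.
\end{itemize}
\end{lemma}

\begin{proof}
For (i), restrict scalars to $\FF_q(u_1,\dots,u_j)$ and use fraction-free elimination and interpolation. Cramer's rule bounds the degrees. Trager's norm method \cite{trager} reduces factoring in $K[Z]$ to factoring in $\FF_q[u_1,\dots,u_j,Z]$. For bounded $j$ the latter reduces in polynomial time to univariate factoring \cite{lenstra}. If $\beta_1,\dots,\beta_k$ is a basis of an \'etale algebra, then $\sum a^i\beta_i$ is a primitive element for all but at most $k^3$ values $a\in\FF_p$. This gives (ii). For (iii), factor the minimal polynomial of a primitive element over the extension, and use (i).

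For (iv), write $L\otimes_KL$ as a product of fields. An element $a\in L$ has all its conjugates in $L$ if and only if, in each factor, the image of $1\otimes a$ lies in the image of $L\otimes1$. These elements form the largest Galois subextension, and the condition is $K$-linear.
\end{proof}

By (ii) we can list all fields obtained from $K$ by adjoining a bounded number of roots of given polynomials. The next lemma gives access to the coefficients of an algebraic power series without iterating Newton's polygon.

\begin{lemma}\label{lem:puiseux}
Let $\kappa$ be a field and let $F\in\kappa[\sigma,Y]$ be monic and separable in $Y$, of total degree at most $\Delta$. Let $M\geq1$ be such that $M!$ is invertible in $\kappa$, and let $a_0,\dots,a_M\in\kappa$. Then there is a nonzero $Q\in\kappa[Z]$ of degree at most $\Delta$ such that
$$Q(a_0c_0+\dots+a_Mc_M)=0$$
for every root $\sum c_j\sigma^j\in\bar\kappa[[\sigma]]$ of $F$. The coefficients of $Q$ are polynomial expressions over the prime field, of degree at most $(2\Delta M)^c$, in the $a_j$ and the coefficients of $F$. For presented $\kappa$ a polynomial algorithm finds $Q$.
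\end{lemma}

\begin{proof}
The derivation $\partial=d/d\sigma$ extends uniquely to the \'etale algebra $\kappa(\sigma)[Y]/(F)$. Let $\mathfrak d\in\kappa[\sigma]$ be the discriminant of $F$. It is divisible by $F_Y$ in $\kappa[\sigma,Y]/(F)$, so this ring contains $\mathfrak d\,\partial Y=-\mathfrak dF_\sigma/F_Y$. By induction it contains $\mathfrak d^j\partial^jY$, and the degrees of these elements grow linearly in $j$.

Put $w=\sum a_j\partial^jY/j!$. The norm of $\mathfrak d^M(Z-w)$ is a nonzero element of $\kappa[\sigma,Z]$. Let $Q$ be the coefficient of the lowest power of $\sigma$ which occurs in it. If we substitute a root $\sum c_j\sigma^j$ for $Y$, then $w$ becomes a power series with constant term $\sum a_jc_j$. This series is a zero of the norm, so its constant term is a zero of $Q$.
\end{proof}

\begin{lemma}\label{lem:ramification}
There is a polynomial algorithm which, given a presented field $K$, a nonzero $\delta\in K[x]$ and a finite extension $E/K(x)$, decides whether $E\otimes_K\bar K$ is unramified at all $\xi\in\bar K$ with $\delta(\xi)\neq0$.
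\end{lemma}

\begin{proof}
Choose a primitive element $\alpha$ which is integral over $K[x]$. Let $M$ exceed the degree of the discriminant of its minimal polynomial. We test whether the characteristic polynomials of the derivatives $d^j\alpha/dx^j$, for $j\leq M$, have coefficients in $K[x,1/\delta]$.

In the unramified case the conjugates of $\alpha$ are power series at each such $\xi$, so the test succeeds. Suppose that there is ramification at $\xi$. It is tame, so some conjugate of $\alpha$ is a Puiseux series in $x-\xi$ with a least nonintegral exponent $a$. A generator of inertia changes this series by a series of order $a$, and hence $a<M$. For $j=\lceil a\rceil$ the product $a(a-1)\cdots(a-j+1)$ is nonzero in $K$, because $p$ is large. The $j$-th derivative then has a pole, and the test fails.
\end{proof}

\section{Covers of the affine line}\label{sec:covers}

Throughout this section $s\geq1$ is fixed and $H$ is a group of order $N$. An \emph{$H$-cover} is a connected finite \'etale Galois cover with group $H$. Our aim is the following proposition.

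\begin{proposition}\label{prop:covers}
There is a polynomial algorithm which, given $H$, a presented field $K$ and a separable $\delta\in K[x]$ of degree $s$, produces a list of irreducible polynomials in $K(x)[Z]$ with the following property. Let $U\subset\Aff^1_K$ be defined by $\delta\neq0$. Then the function field of every $H$-cover of $U_{\bar K}$ is generated over $\bar K(x)$ by a root of a polynomial in the list.
\end{proposition}

The list is allowed to contain superfluous polynomials. We first define a power series, and we study it over $\CC$ in Lemma \ref{lem:complex} and in characteristic $p$ in Lemma \ref{lem:charp}.

Let $\kappa$ be a field with an element $\zeta$ of multiplicative order $N$. Let $b_1,\dots,b_s\in\kappa$ be distinct, put $\delta=\prod(x-b_i)$, and let $U=\Aff^1\setminus\{b_1,\dots,b_s\}$. Let $\mathbf g=(g_1,\dots,g_s)$ generate $H$. For $0\leq a<N$ the element $\varepsilon_{i,a}=N^{-1}\sum_{j=0}^{N-1}\zeta^{-aj}g_i^j$ of $\kappa[H]$ is the projector onto the $\zeta^a$-eigenspace of $g_i$. Put
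$$T_i=\sum_{a=0}^{N-1}\Bigl(1-\frac t{x-b_i}\Bigr)^{a/N}\varepsilon_{i,a},$$
expanded in powers of $t$. Let $P_i$ take the principal part at $x=b_i$ of each coefficient of a series in $t$. Since $T_i\equiv1\pmod t$, the equation
\begin{equation}\label{eq:RH}
\mathbf Y=1+\sum_{i=1}^sP_i\bigl(\mathbf Y(1-T_i^{-1})\bigr)
\end{equation}
determines recursively a unique $\mathbf Y=\sum_{h\in H}y_hh$ with $y_h\in\kappa[x,1/\delta][[t]]$. We have
\begin{equation}\label{eq:constant}
y_1\equiv1,\qquad y_h\equiv0\pmod t\quad\text{for }h\neq1.
\end{equation}
By induction, the coefficient of $t^j$ in $y_h$ is a universal homogeneous polynomial of degree $j$ over $\ZZ[1/N,\zeta]$ in the quantities $1/(x-b_i)$ and $1/(b_i-b_k)$, $i\neq k$. There are boundedly many such quantities. Thus, over a presented field, the recursion computes polynomially many coefficients in polynomial time.

Let $X\subset\Aff^2$ be the complement of the lines
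\begin{equation}\label{eq:lines}
x=b_i,\qquad x-t=b_i,\qquad t=b_i-b_j\qquad(1\leq i,j\leq s).
\end{equation}
Put $e=(N^{2s})!$, and let $X'$ be the open subset of the $(x,\sigma)$-plane on which $\delta(x)$, all $1-\sigma^e(x-b_i)$ and all $1-\sigma^e(b_i-b_j)$ are nonzero. The substitution $t=\sigma^{-e}$ maps $X'\setminus\{\sigma=0\}$ to $X$. We identify the divisor $\sigma=0$ in $X'$ with $U$.

\begin{lemma}\label{lem:complex}
Let $\kappa=\CC$ and $\zeta=\zeta_N$. There is a connected finite \'etale cover $\tilde X\to X$ of degree at most $N^{2s}$, with an action of $H$ over $X$, such that the following statements hold.
\begin{itemize}
\item[(i)] The function field $E$ of $\tilde X$ contains $\CC(x,t)(y_h:h\in H)$. Every nontrivial element of $H$ moves $y_1$ to some $y_h$ with $h\neq1$.
\item[(ii)] The series $y_1$ satisfies a nonzero equation in $\CC[x,t,Y]$ of total degree at most $\Delta_0=(2N)^{c}$, where $c$ depends only on $s$.
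\item[(iii)] The pullback of $\tilde X$ extends to a finite \'etale cover of $X'$. Its restriction to $U$ has an $H$-stable component $W(\mathbf g)$ which is an $H$-cover. Every $H$-cover of $U$ is isomorphic to $W(\mathbf g)$ for some $\mathbf g$.
\end{itemize}
\end{lemma}

Statement (ii) is what makes the algorithm polynomial. We derive it from vanishing theorems on a compactification of $\tilde X$, and from a characterization of $y_1$ by linear conditions.

\begin{proof}[Proof of Lemma \ref{lem:complex}]
Choose a ray from the origin which is not parallel to any $b_i-b_j$ with $i\neq j$. For $t$ on this ray the segments $[b_i,b_i+t]$ are disjoint. Let $W_t\to\PP^1$ be the connected Galois cover obtained by cutting $N$ copies of $\PP^1$ along these segments and regluing them along the $i$-th segment by $g_i$. It is unramified at $\infty$.

Take small disjoint discs around the $b_i$. Consider the Banach space of $\CC[H]$-valued functions which are holomorphic outside the discs, including at $\infty$, and have absolutely summable Fourier series on the boundary circles. The linear operator in (\ref{eq:RH}) has norm $O(|t|)$ on this space. So for small $t$ the equation has a unique solution there, and the series $\mathbf Y$ converges to it. The equation says that $\mathbf Y(\infty)=1$ and that $\mathbf YT_i^{-1}$ extends holomorphically to the $i$-th disc. Continuation around $b_i+t$ multiplies $T_i$ by $g_i$. Hence the $y_h$ are the branches of one meromorphic function $y$ on $W_t$ with the following property.
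\begin{itemize}
\item[$(*)$] The poles of $y$ lie above the $b_i$, and each has order less than the ramification index. Above $\infty$ the function $y$ takes the value $1$ on the sheet labelled $1$, and the value $0$ on all other sheets.
\end{itemize}
Conversely, suppose that $\mathbf Y$ is formed from the branches of a function satisfying $(*)$. Then $\mathbf YT_i^{-1}$ is single-valued on the $i$-th disc with $b_i$ and $b_i+t$ removed. At both points it grows more slowly than a simple pole, so it is holomorphic. Thus $(*)$ determines $y$ uniquely for small $t$.

Let $T$ be the complement of the points $b_i-b_j$ in the $t$-line. The curves $\PP^1\setminus\{b_i,b_i+t:1\leq i\leq s\}$ form a topological fibre bundle over $T$, with the section $x=\infty$. Its fundamental group is $\Pi\rtimes\pi_1(T)$, with $\Pi$ free of rank $2s-1$. For a small base point $t$ on our ray, $W_t$ corresponds to a surjection $\Pi\to H$. The stabilizer of this homomorphism in $\pi_1(T)$ has index at most $N^{2s-1}$, and it defines a finite cover $B\to T$. Extend the homomorphism so that it is trivial on $\pi_1(B)$. By the Riemann existence theorem we obtain an algebraic $H$-cover $\tilde X\to X\times_TB$. Along the lift of our ray to $B$, its completed fibres are the curves $W_t$.

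The $N$ points above $\infty$ are sections over $B$. The linear problem $(*)$ has a unique solution on infinitely many fibres. By generic base change it has a unique solution $y\in E$ on the generic fibre, and this solution specializes to the previous ones for all but finitely many small $t$. The $H$-translates of $y$ restrict to the $y_h$ on the sheet labelled $1$. This proves (i).

The extension in (iii) exists by Abhyankar's lemma and purity of the branch locus, because $e$ is divisible by every ramification index along $t=\infty$. Let $\rho>\max|b_i|$. Over the product of $\{x\in U:|x|<\rho\}$ with a small disc around $\sigma=0$, the extension is a topological covering. So its restrictions to $\sigma=0$ and to a small $\sigma\neq0$ are $H$-equivariantly isomorphic. Choose $\sigma$ so that $\sigma^{-e}$ lies on our ray. We find a component $W(\mathbf g)$ which is obtained by cutting along the parallel rays from the $b_i$ to $\infty$ and regluing by the $g_i$. The complement of these rays in $\CC$ is simply connected. Hence every $H$-cover of $U$ arises in this way.

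It remains to prove (ii). We first construct a primitive element of $E$ with an equation of small degree. Let $S$ be a smooth projective model of $E$ on which $(x,t)$ defines a morphism $\nu:S\to\PP^2$. The vanishing theorems of Grauert--Riemenschneider and Kawamata--Viehweg \cite[Section 4.3]{lazarsfeld} give
$$H^i(\PP^2,\nu_*\omega_S(j))=H^i(S,\omega_S\otimes\nu^*\mathcal O(j))=0\qquad(i,j>0).$$
So $\nu_*\omega_S(3)$ is $0$-regular in the sense of Castelnuovo--Mumford, and hence globally generated. Write its sections as $w\,dx\wedge dt$, with the twist supported on the line at infinity. The functions $w$ span $E$ over $\CC(x,t)$, so a general one is a primitive element. Along a prime divisor which lies over a curve in $\PP^2$ with ramification index $e_0$, the function $w$ has a pole of order at most $e_0-1$. Let $\lambda$ be the product of the equations of the lines (\ref{eq:lines}). Then $z=\lambda w$ is integral over $\CC[x,t]$, and above the line at infinity its pole order is at most $e_0(\deg\lambda+1)$. Therefore its minimal polynomial $\Phi(x,t,Z)$ has total degree at most $N^{2s}(\deg\lambda+1)$.

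Let $\mathfrak d(x,t)$ be the discriminant of $\Phi$. The function $\delta y$ is integral over $\CC(t)[x]$, so
\begin{equation}\label{eq:uj}
\mathfrak d\,\delta\,y=\sum_{0\leq j<\deg_Z\Phi}u_jz^j,\qquad u_j\in\CC(t)[x].
\end{equation}
Since $y$ is finite above $x=\infty$, inverting the Vandermonde matrix of the conjugates of $z$ gives $\deg_xu_j\leq(2N)^c$.

Now we work over an algebraic closure $\Omega$ of $\CC(t)$, with the absolute height which extends the degree of rational functions. On each component of the curve defined by $E\otimes_{\CC(t)}\Omega$, the function $y$ is the unique solution of $(*)$. So the coefficients of the $u_j$ are the unique solution of the linear system which expresses $(*)$ at the places above $x=\infty$ and above the roots $\xi\in\Omega$ of $\mathfrak d\delta$. This system has at most $(2N)^c$ unknowns and equations. Its entries are polynomials of degree at most $(2N)^c$ in $t$, the $\xi$, and the first $(2N)^c$ Puiseux coefficients of $z$ at these places.

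The $\xi$ have height at most $(2N)^c$. The same holds for the Puiseux coefficients, by Lemma \ref{lem:puiseux} applied to $\Phi(\xi+\sigma^{e_0},t,Z)$ with $e_0\leq N^{2s}$. At $\infty$ one substitutes $x=1/\sigma$ and first multiplies $z$ by $\sigma^{\deg\Phi}$. The field $\Omega$ has no archimedean places. Hence the height of a polynomial expression is at most its degree times the sum of the heights of its arguments. Cramer's rule now shows that the coefficients of the $u_j$ are rational functions of $t$ of degree at most $(2N)^c$. Eliminating $z$ from $\Phi=0$ and (\ref{eq:uj}) proves (ii).
\end{proof}

To pass to characteristic $p$ we use Grothendieck's specialization theorem \cite[XIII, 2.9]{sga1}. Let $R$ be a complete discrete valuation ring with algebraically closed residue field of characteristic $p$. Let $\mathcal X$ be the complement of a relative normal crossings divisor in a smooth proper $R$-scheme with geometrically connected fibres. The theorem says that $\mathcal X$, its special fibre and its geometric generic fibre have the same prime-to-$p$ fundamental group. In particular they have the same finite \'etale covers of degree less than $p$.

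\begin{lemma}\label{lem:charp}
Let $\kappa$ be a countable algebraically closed field of characteristic $p>\max(4^s,N^{2s})$.
\begin{itemize}
\item[(i)] For every $\mathbf g$, the series $y_1$ satisfies a nonzero equation in $\kappa[x,t,Y]$ of total degree at most $\Delta_0$.
\item[(ii)] For every $H$-cover $W$ of $U$, there are a tuple $\mathbf g$ and a $\kappa(x)$-embedding
$$\kappa(x,t)(y_1)\longrightarrow\kappa(W)((\sigma)),\qquad t\longmapsto\sigma^{-e},$$
such that no nontrivial element of $H$ fixes all coefficients of the image of $y_1$.
\end{itemize}
\end{lemma}

\begin{proof}
Let $R$ be the ring of Witt vectors of $\kappa$. The relations $b_i-b_j=b_k-b_l$ which hold in $\kappa$ form an integer linear system whose minors have absolute value at most $4^s$. We can therefore lift the $b_i$ to $R$ so that all these relations persist. Lift $\zeta$ to a root of unity. Identify an algebraic closure of the fraction field of $R$ with $\CC$ in such a way that $\zeta$ becomes $\zeta_N$.

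The complex series $y_h$ then lie in $R[x,1/\delta][[t]]$, and they reduce to the series over $\kappa$. The equations of degree at most $\Delta_0$ for $y_1$ form a linear space defined over the fraction field of $R$. It is nonzero by Lemma \ref{lem:complex}. Reducing a primitive element of this space gives (i).

Let $\mathcal X$, $\mathcal X'$ and $\mathcal U$ be the evident models of $X$, $X'$ and $U$ over $R$. By our choice of lifts, the lines (\ref{eq:lines}) and the line at infinity have the same incidences in both fibres. So blowing up their multiple points compactifies $\mathcal X$ by a relative normal crossings divisor. Hence $\tilde X$ extends, with its $H$-action, to a finite \'etale cover $\tilde{\mathcal X}\to\mathcal X$ with connected special fibre. Let $\bar E$ be the function field of that fibre.

It follows that the $p$-adic Gauss valuation of $\CC(x,t)$ has exactly one extension to $E$, and that its residue field is $\bar E$. On the subfield generated by the $y_h$, this extension must agree with the Gauss valuation on power series. Thus the $y_h$ reduce to elements of $\bar E$, and these generate a copy of the field $\kappa(x,t)(y_h:h\in H)$. By Lemma \ref{lem:complex} (i) and (\ref{eq:constant}), the element $y_1\in\bar E$ has trivial stabilizer in $H$.

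The cover $W$ lifts to an $H$-cover of $\mathcal U$. Choose $\mathbf g$ so that the geometric generic fibre of this lift is $W(\mathbf g)$. The pullback of $\tilde{\mathcal X}$ to $\mathcal X'\setminus\mathcal U$ is unramified at the generic point of $\mathcal U$, which has characteristic zero. By purity it extends to a finite \'etale cover $\mathcal Y\to\mathcal X'$. Lemma \ref{lem:complex} (iii) and the specialization theorem for $\mathcal U$ show that $W$ is an $H$-stable component of the divisor $\sigma=0$ in the special fibre of $\mathcal Y$. The completed local ring at its generic point is $\kappa(W)[[\sigma]]$. This gives an $H$-equivariant embedding $\bar E\to\kappa(W)((\sigma))$, and (ii) follows.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:covers}]
Let $K_1$ be obtained from $K$ by adjoining the roots $b_i$ of $\delta$ and an element $\zeta$ of order $N$. We carry out the following steps for each of the at most $N^s$ generating tuples $\mathbf g$.

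We compute $y_1$ modulo $t^{2\Delta_0^2+1}$. By linear algebra we find a nonzero $F\in K_1[x,t,Y]$ of total degree at most $\Delta_0$ such that $F(x,t,y_1)$ vanishes to this order. It exists by Lemma \ref{lem:charp} (i), which also shows that the irreducible equation $F_0$ of $y_1$ has degree at most $\Delta_0$. The resultant of $F$ and $F_0$ with respect to $Y$ has degree at most $2\Delta_0^2$ in $t$. It lies in the ideal $(F,F_0)$, so substituting $y_1$ shows that it is divisible by $t^{2\Delta_0^2+1}$. Hence it is zero, and $F(x,t,y_1)=0$.

Put $\tau=1/t$. After removing repeated factors of $F$, we find a nonzero $b\in K_1[x,\tau]$ and a monic separable $F^*\in K_1[x,\tau][Y]$ with the root $by_1$. For each $e'\leq\Delta_0$ we consider $F^*(x,\sigma^{e'},Y)$, and we let $M$ be one more than the $\sigma$-degree of its discriminant. For each $a\in\{0,1,\dots,NM\}$ we apply Lemma \ref{lem:puiseux} over $K_1(x)$ with $a_j=a^j$. We take the norm of the resulting polynomial down to $K(x)[Z]$, and we add its irreducible factors to the list. This is a polynomial algorithm.

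Let $W$ be an $H$-cover of $U_{\bar K}$, and choose $\mathbf g$ by Lemma \ref{lem:charp} (ii). The image of $by_1$ is an integral Puiseux series in $\tau$ with coefficients in $\bar K(W)$. Its degree over $\bar K(W)((\tau))$ is at most $\Delta_0$, so it equals $\sum_{j\geq0}c_j\tau^{j/e'}$ for some $e'\leq\Delta_0$. Any $h\neq1$ in $H$ moves it to a different root of $F^*$. By the choice of $M$, the element $h$ therefore moves one of $c_0,\dots,c_M$. So $h$ fixes $\sum_{j\leq M}a^jc_j$ for at most $M$ values of $a$. For one of the values which we tried, this sum has trivial stabilizer. It then generates $\bar K(W)$ over $\bar K(x)$, and it is a root of a polynomial in the list.
\end{proof}

\section{Cohomology}\label{sec:cohomology}

We first compute the cohomology of open subsets of the line, and then we treat arbitrary dimension by induction. A \emph{module over $K$} means a finite-dimensional $\FF_\ell$-representation of $G_K$. It is given by a presented finite Galois extension of $K$, together with a matrix for each automorphism.

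\begin{proposition}\label{prop:line}
Fix $r$ and $s\geq1$. There is a polynomial algorithm which, given a presented field $K$, a separable $\delta\in K[x]$ of degree $s$, and a module $V$ over $K(x)$ of dimension at most $r$ which is unramified on $U=\{\delta\neq0\}$, computes the modules $H^i_c(U_{\bar K},V)$ over $K$. Their dimensions are at most $rs$.
\end{proposition}

The polynomials in Proposition \ref{prop:covers} may have splitting fields of exponential degree, because of the constants in their roots. We avoid these fields by means of Lemma \ref{lem:fields} (iv).

\begin{proof}[Proof of Proposition \ref{prop:line}]
By Poincar\'e duality $H^i_c(U_{\bar K},V)$ is dual to $H^{2-i}(U_{\bar K},V^\vee(1))$, and $H^2$ vanishes on an affine curve. After replacing $V$ by $V^\vee(1)$, it suffices to compute $H^0(\pi,V)$ and $H^1(\pi,V)$ for $\pi=\pi_1(U_{\bar K})$. Let $E_V/K(x)$ be the field cut out by $V$.

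We may assume that $p$ exceeds the order of $\Gamma=V^{rs}\rtimes\GL(V)$, which is at most $\ell^{r^2(s+1)}$. The prime-to-$p$ quotient of $\pi$ is generated by $s$ elements \cite[XIII, 2.12]{sga1}. So the space of cocycles $\pi\to V$ is spanned by $rs$ cocycles, and these define a homomorphism $\pi\to\Gamma$. Its image $H$ has $s$ generators, and inflation gives $H^1(H,V)=H^1(\pi,V)$. Its kernel consists of the elements which act trivially on $V$ and on which all cocycles vanish. This kernel is normal in $\pi_1(U)$. Hence the corresponding extension $\mathcal M$ of $K^s(x)$ is Galois over $K(x)$, and it contains $E_V$.

The algorithm applies Proposition \ref{prop:covers} to every subgroup of $\Gamma$ with $s$ generators. For each listed polynomial $P$ we clear denominators, and we choose $x_0\in\FF_p$ such that $P(x_0,Z)$ is separable of the same degree. We form all fields obtained from $E_V$ by adjoining $s+1$ roots of $P(x,Z)$ and $s+1$ roots of $P(x_0,Z)$, with repetitions allowed. In each of them we compute the largest subfield $E$ which is Galois over $K(x)$. It contains $E_V$. Using Lemma \ref{lem:ramification}, we discard $E$ if it is ramified on $U_{\bar K}$.

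We claim that one of the remaining fields satisfies $EK^s=\mathcal M$. Some listed $P$ has a root $\theta$ with $\mathcal M=K^s(x)(\theta)$. Expansion at $x_0$ embeds $\mathcal M$ into $K^s((x-x_0))$. The action of $G_K$ on coefficients then gives $\Gal(\mathcal M/K(x))=H\rtimes G_K$. Let $C$ be the centralizer of $H$ in $G_K$, which is a normal subgroup of this product. Let $h_1,\dots,h_s$ generate $H$, and put $h_0=1$ and $\theta_i=h_i\theta$.

Suppose that $h\gamma\in H\rtimes G_K$ fixes all $\theta_i$ and all constants $\theta_i(x_0)$. Then $\gamma$ fixes these constants, and so by Hensel's lemma it fixes the series $\theta_i$. It follows that $h=1$ and that $\gamma$ commutes with each $h_i$. Thus the field generated by the $\theta_i$ and the $\theta_i(x_0)$ contains $\mathcal M^C$. This field is Galois over $K(x)$, and $\mathcal M^CK^s=\mathcal M$ because $C\cap H=1$. The claim follows.

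For each remaining $E$, we choose $x_1\in\FF_p$ at which the minimal polynomial of an integral primitive element stays separable. A root of the specialized polynomial generates a residue field $K_2$ of $E$, which is Galois over $K$. The field $EK_2$ embeds into $K_2((x-x_1))$. Hence $\Lambda=\Gal(EK_2/K_2(x))$ is the geometric Galois group of $E$, and it is a quotient of $\pi$. Linear algebra over $\FF_\ell$ gives $H^0(\Lambda,V)$ and $H^1(\Lambda,V)$ with their actions of $\Gal(K_2/K)$. The first module is $H^0(\pi,V)$. The second embeds $G_K$-equivariantly into $H^1(\pi,V)$, and by the claim equality holds for some $E$. We return the result of largest dimension.
\end{proof}

The induction needs a set of bad fibres of bounded cardinality which does not depend on the sheaf.

\begin{lemma}\label{lem:lisse}
Fix $n$ and $d$. There are an integer $s$ and a polynomial algorithm with the following property. Given a presented field $K$ and $X\subseteq\Aff^n_K$ defined by polynomials of degree at most $d$, it finds a nonconstant separable $\delta\in K[x]$ of degree at most $s$. If $f:X\to\Aff^1$ is the last coordinate, and $\mathcal F$ is a lisse $\FF_\ell$-sheaf on $X$ which is trivialized by a torsor under a group of order prime to $p$, then all $R^if_!\mathcal F$ are lisse on $\{\delta\neq0\}$.
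\end{lemma}

We use Deligne's theorem on tame direct images; see \cite[Th. finitude, Appendice]{sga412} and \cite[4.7.1]{katz}. Suppose that a scheme over a smooth curve is the complement of a relative normal crossings divisor in a smooth proper scheme over that curve. Then the higher direct images with compact support of a lisse sheaf which is tame along the divisor are lisse.

\begin{proof}[Proof of Lemma \ref{lem:lisse}]
By linear algebra we may assume that $X$ has $\binom{n+d}d$ equations. Such systems are parametrized by an affine space over $\ZZ$. Let $T$ be an integral closed subscheme of this space whose function field $\kappa$ has characteristic zero. Consider the fibre of the universal map $f$ over the generic point of $\Aff^1_\kappa$. By resolution of singularities, it is a finite disjoint union of smooth locally closed subvarieties, each of which is the complement of a normal crossings divisor in a smooth projective variety over $\kappa(x)$.

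These data spread out over an open set $\{\delta_T\neq0\}\subset\Aff^1_T$, for some nonzero $\delta_T\in\mathcal O(T)[x]$. Take a point of $T(K)$ at which $\delta_T$ is not the zero polynomial. Deligne's theorem and excision show that the $R^if_!\mathcal F$ are lisse where $\delta_T\neq0$.

We repeat this for the components of the proper closed subset of $T$ on which all coefficients of $\delta_T$ vanish. By noetherian induction we obtain finitely many pairs $(T,\delta_T)$, which cover all points outside finitely many characteristics. They depend only on $n$ and $d$, and we make them part of the algorithm. It selects a pair which applies to $X$, and it returns the squarefree part of $x\delta_T$.
\end{proof}

Let $X$, $G$ and $Y$ be as in Theorem \ref{thm:artin}, and let $\rho$ be an $\FF_\ell$-representation of $G$ of dimension at most $r$. They define a lisse sheaf $\mathcal F$ on $X$. Its stalk at $x\in X(K)$ is $\rho\circ\phi$, where $\phi:G_K\to G$ is defined by $\gamma(y)=\phi(\gamma)^{-1}y$ for a point $y$ above $x$. With this convention the geometric Frobenius at $x\in X(\FF_q)$ acts by $\rho(\Frob_x)$. For $\xi\in K^{n-j}$, let $X_\xi\subseteq\Aff^j_K$ be the fibre of $X$ on which the last $n-j$ coordinates equal $\xi$. We put
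$$\mathcal E(K,\xi)=\sum_i(-1)^i\bigl[H^i_c(X_\xi\otimes_K\bar K,\mathcal F)\bigr]$$
in the Grothendieck group of modules over $K$.

\begin{proposition}\label{prop:general}
Fix $n,d,r$ and $0\leq j\leq n$. There is a polynomial algorithm which, given $X,Y,G,\rho$, a presented field $K$ and $\xi\in K^{n-j}$, computes modules $V^+,V^-$ over $K$ such that $\mathcal E(K,\xi)=[V^+]-[V^-]$. Their dimensions are bounded in terms of $n,d,r$.
\end{proposition}

\begin{proof}
We use induction on $j$. Let $j=0$. If $\xi\notin X(K)$, then $\mathcal E(K,\xi)=0$. Otherwise we specialize the algebra of $Y$ at $\xi$ and select a field factor. It is Galois over $K$, and its group is identified with its stabilizer in $G$. This gives $\phi$ and the stalk $\rho\circ\phi$.

Let $j\geq1$. We apply Lemma \ref{lem:lisse} to $f:X_\xi\to\Aff^1_K$ and obtain $\delta$ and $U=\{\delta\neq0\}$. By induction we compute $\mathcal E(K(x),(x,\xi))$ as a difference of two modules of bounded dimension. We pass to the compositum of their fields, find their composition factors, and cancel isomorphic factors. Since the dimensions are bounded, we can do this by running through all subspaces and all matrices. The result is an expression $\sum n_kV_k$, with nonzero integers $n_k$ and pairwise nonisomorphic simple modules $V_k$.

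By proper base change this class is the alternating sum of the generic stalks of the $R^if_!\mathcal F$. So each $V_k$ is a composition factor of one of these stalks, and it is unramified on $U$. Since $G_{K(x)}$ surjects onto $\pi_1(U)$, the same identity holds in the Grothendieck group of lisse sheaves on $U$. The Leray spectral sequence and excision now give
$$\mathcal E(K,\xi)=\sum_{k,i}(-1)^in_k\bigl[H^i_c(U_{\bar K},V_k)\bigr]+\sum_\beta\mathrm{Ind}_{K(\beta)}^K\mathcal E\bigl(K(\beta),(\beta,\xi)\bigr).$$
Here $\beta$ runs over one root of each irreducible factor of $\delta$.

Proposition \ref{prop:line} computes the first sum. The classes over the fields $K(\beta)$ are known by induction. To induce one of them, we need the Galois closure over $K$ of a Galois extension of $K(\beta)$. This closure is the compositum of at most $s$ conjugate fields, so Lemma \ref{lem:fields} computes it. The number of terms and their dimensions are bounded, and we collect them into $V^+$ and $V^-$. Altogether we have composed a bounded number of polynomial algorithms.
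\end{proof}

\section{Character sums and Kummer covers}\label{sec:proofs}

We now deduce the three theorems from Proposition \ref{prop:general}.

\begin{proof}[Proof of Theorem \ref{thm:artin}]
Let $S$ be the sum in the theorem. It is a sum of at most $rq^n$ roots of unity of order dividing $m$. The coefficients of the $m$-th cyclotomic polynomial have absolute value less than $2^m$. So the coordinates of $S$ in the power basis of $\ZZ[\zeta_m]$ have absolute value at most $2^{m^2}rq^n$. It therefore suffices to know $S$ modulo $O(m^2+\log q)$ distinct primes. By the quantitative form of Linnik's theorem \cite[Corollary 18.8]{ik}, there are that many primes $\ell\equiv1\pmod m$ with $r<\ell\leq(2m\log q)^c$.

Such a prime splits completely in $\ZZ[\zeta_m]$. Hence $S$ modulo $\ell$ is determined by its images under the homomorphisms $\lambda:\ZZ[\zeta_m]\to\FF_\ell$. The algebra $\FF_\ell[G]$ is split semisimple, and its simple modules can be found in time polynomial in $\ell$ and $m$ \cite{ronyai}. The orthogonality relations then give a representation $\rho$ over $\FF_\ell$ of dimension $\psi(1)$ with trace $\lambda\circ\psi$.

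By the Grothendieck trace formula with $\FF_\ell$-coefficients \cite[Rapport]{sga412}, $\lambda(S)$ is the trace of the geometric Frobenius on $\sum(-1)^i[H^i_c(X_{\bar\FF_q},\mathcal F)]$. Proposition \ref{prop:general}, with $j=n$ and $K=\FF_q$, computes this class. Its input has size at most $(2mD\log q)^c$. This gives the stated running time under the stated condition on $p$.
\end{proof}

In small characteristic we turn to the theorem of Lauder and Wan, which we recalled in Section \ref{sec:problems}.

\begin{proof}[Proof of Theorem \ref{thm:sums}]
Let $X\subset\Aff^{n+1}$ be defined by $g_1=\dots=g_r=0$ and $x_0f_1\cdots f_r=1$. The equations $y_i^m=f_i$ define a torsor of size $rd$ over $X$ under $G=\mu_m(\FF_q)^r$. Here $\Frob_x=(f_i(x)^{(q-1)/m})_i$. So our sum is $\sum\psi(\Frob_x)$ for a character $\psi$ of $G$ of degree one. Theorem \ref{thm:artin} computes it if $p>(2m\log q)^c$.

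Suppose that $p\leq(2m\log q)^c$. For each prime $m'$ dividing $m$, we start from an element of order $m'$ and extract $m'$-th roots in $\FF_q$ for as long as possible. The product $b$ of the resulting elements generates $\FF_q^\times$ modulo $m$-th powers. For each $(j_1,\dots,j_r)\in\{0,\dots,m-1\}^r$, we use \cite{lw} to count the solutions of
$$x\in X(\FF_q),\qquad f_i(x)=b^{j_i}y_i^m\quad(1\leq i\leq r).$$
Their number is $m^r$ times the number of $x\in X(\FF_q)$ with $\chi(f_i(x))=\chi(b)^{j_i}$ for all $i$. These counts determine the sum. They take time polynomial in $p$, $m$ and $\log q$, and hence in $m$ and $\log q$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:zeta}]
By Bombieri's bound \cite{bombieri}, the numerator and the denominator of the zeta function of $Y$ have degree at most $B=(4md+9)^{n+r}$. Linear algebra therefore recovers the zeta function from the numbers $|Y(\FF_Q)|$ with $Q=q^j$ and $j\leq2B$. The fields $\FF_Q$ can be constructed with the factoring subroutine \cite{shoup}.

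The number of $x\in\FF_Q$ with $x^{m_i}=u$ is $1$ if $u=0$. Otherwise it is the sum of $\chi(u)$ over the characters of $\FF_Q^\times$ with $\chi^{m_i}=1$. It follows that
$$|Y(\FF_Q)|=\sum_{I\subseteq\{1,\dots,n\}}\ \sum_{(\chi_i)_{i\in I}}\ \sum_u\ \prod_{i\in I}\chi_i(u_i).$$
Here $\chi_i^{m_i}=1$, and $u$ runs over the common zeros of $g_1,\dots,g_r$ in $\FF_Q^n$ with $u_i\neq0$ exactly for $i\in I$. There are at most $(m+1)^n$ inner sums. All $\chi_i$ are powers of one character of order $\gcd(m_1\cdots m_n,Q-1)\leq m^n$, which we obtain by factoring a cyclotomic polynomial. Theorem \ref{thm:sums}, with $r+n$ in place of $r$, computes each inner sum in time $(2m\log q)^c$.
\end{proof}

We close with a remark on mixed sums. If a nontrivial additive character of a further polynomial $h$ of bounded degree is inserted in Theorem \ref{thm:sums}, then the sum lies in $\ZZ[\zeta_{mp}]$. Adding the equations $z^p-z=h(x)-a$, with one $a$ of each trace, to the systems counted by \cite{lw} evaluates it in time polynomial in $mp$ and $\log q$. Together with Theorem \ref{thm:sums}, this shows that every complete character sum of fixed degree, in a fixed number of variables and polynomials, can be computed in time polynomial in $\log q$ and in the orders of its characters.

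\end{document}
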